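\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmnn}{Theorem}
\newtheorem*{conjnn}{Conjecture}
\theoremstyle{remark}
\newtheorem{oss}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\hk}{hyperk\"ahler }
\newcommand{\td}{\operatorname{td}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\so}{\mathfrak{so}}

\begin{document}
\title[Symplectic quotients of hyperk\"ahler manifolds]{Symplectic quotients of hyperk\"ahler manifolds of arbitrary deformation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite groups of symplectic automorphisms of compact \hk manifolds, with no assumption on the deformation type. We prove that in dimension at least eight the quotient by a nontrivial such group never has a crepant resolution. This bound is optimal. In dimension at least twenty we prove that the quotient is always terminal.
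\end{abstract}
\maketitle

\section*{Introduction}
The quotient of a $K3$ surface by a finite symplectic group is resolved by another $K3$ surface. This fact underlies the classification of such groups by Nikulin \cite{nik} and Mukai \cite{muk}. On manifolds of $K3^{[n]}$ type, Mongardi \cite{mon} and Huybrechts \cite{huy} described finite symplectic groups in terms of Conway's group. H\"ohn and Mason \cite{hm} listed them for $n=2$, and Fu, Wang and Zheng \cite{fwz} recently proved the criterion conjectured in \cite{mon}.

A main reason to look for these groups is the hope of resolving their quotients and obtaining further \hk manifolds. This works for some fourfolds, by Fujiki \cite{fuj} and Kawatani \cite{kaw}. It also works in dimension six: Floccari \cite{flo} showed that every sixfold of generalised Kummer type has a quotient by $(\mathbb{Z}/2)^5$ with a resolution of $K3^{[3]}$ type, see also \cite{ff}. Bertini, Grossi, Mauri and Mazzon \cite{bgmm} analysed the groups induced from a surface on its Hilbert schemes or generalised Kummer varieties, and found no example of higher dimension. These results start from a known deformation type. Here we show that the series of examples stops in dimension six for all \hk manifolds, known or not.

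\begin{thmnn}
Let $X$ be a compact \hk manifold of dimension at least $8$ and let $G\neq1$ be a finite group of symplectic automorphisms of $X$. Then $X/G$ has no crepant resolution.
\end{thmnn}
This is Theorem \ref{thm:resolution}. Nothing is assumed about Betti numbers, projectivity or Lagrangian fibrations. In larger dimension not even a partial resolution exists:

\begin{thmnn}
Let $X$ be a compact \hk manifold of dimension at least $20$. Then the fixed locus of a nontrivial symplectic automorphism of finite order has codimension at least $4$. Equivalently, all finite symplectic quotients of $X$ are terminal.
\end{thmnn}
This is Theorem \ref{thm:terminal}. Our estimates do not give terminality in dimensions $8$ to $18$, and we leave the following open.
\begin{conjnn}
The second theorem holds in every dimension at least $8$.
\end{conjnn}

The automorphisms to be excluded act trivially on the second cohomology (Remark \ref{oss:trivial}), so the lattice methods of \cite{mon} do not see them. We use characteristic classes instead. A fixed component $F$ of codimension two gives an exceptional divisor $E$ on a partial resolution $Y$ of the quotient. The formula of Hitchin--Sawon \cite{hs} and Nieper-Wi\ss kirchen \cite{nw} for $\td_Y^{1/2}$ computes certain integrals over $F$ exactly. We show that these integrals have nonnegative integrands. This forces the Beauville--Bogomolov square of $E$ to be small (Theorem \ref{thm:rho}), which is the key new point. A refinement of Jiang's positivity theorem \cite{jia} then shows that it is too small for the Riemann--Roch theorem to hold.

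The paper is organised as follows. Section \ref{sec:hk} recalls the cohomology of \hk manifolds and orbifolds and refines Jiang's theorem. Section \ref{sec:sub} contains two lemmas on symplectic submanifolds. In Section \ref{sec:rr} we study one automorphism with a fixed component of codimension two, and in Section \ref{sec:commuting} several commuting ones. The main theorems are deduced in Section \ref{sec:quot}. The appendix collects the estimates on Gegenbauer polynomials that we need.

\section*{Notations}
A \hk manifold is a simply connected compact K\"ahler manifold $X$ such that $H^{2,0}(X)$ is spanned by a symplectic form $\sigma$. Its dimension is $2n$, and $H^*(X,\OO_X)=\mathbb{C}[\bar\sigma]/(\bar\sigma^{n+1})$. All automorphisms have finite order and preserve $\sigma$. Their holomorphic Lefschetz number is $n+1$, so they have fixed points. When a finite group acts, we fix an invariant \hk metric. Components of fixed loci are then totally geodesic and symplectic, and the metric restricts to a \hk metric on them.

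An automorphism is a \emph{reflection} if its fixed locus has a component of codimension two, called a \emph{mirror}. We write $\varphi_K$ for the Gegenbauer polynomial $C_K^{(2)}$ of degree $K$, normalised by $\varphi_K(1)=1$.

\section{Hyperk\"ahler manifolds and orbifolds}\label{sec:hk}
Partial resolutions of quotients can be singular, so we work with the following class.

\begin{defn}
A \emph{symplectic orbifold} is a compact K\"ahler orbifold $Y$ of dimension $2n\geq4$, with at most isolated singularities, such that $H^{2,0}(Y)$ is spanned by a symplectic form $\sigma$.
\end{defn}

Every K\"ahler class on $Y$ contains a \hk metric \cite{camp}. The Hodge--Riemann relations and the local Torelli theorem hold. There is a Beauville--Bogomolov form $q$ on $H^2(Y,\R)$, of signature $(3,b_2-3)$, such that $\int_Ya^{2n}$ is a fixed positive multiple of $q(a)^n$. We call this the Fujiki relation; see \cite{fuj} and \cite[Proposition 2.14 and Theorem 3.17]{men}. We are free to multiply $q$ by a positive constant. Characteristic classes are those of the orbifold tangent bundle.

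Let $\widetilde H=\R\alpha\oplus H^2(Y,\R)\oplus\R\beta$, where $\alpha,\beta$ are isotropic, orthogonal to $H^2$, and $(\alpha,\beta)=-1$. On even cohomology put $B(y,y')=(-1)^k\int_Yyy'$ for $y\in H^{2k}$.

\begin{thm}\label{thm:llv}
Let $Y$ be a symplectic orbifold which is not flat.
\begin{enumerate}
\item \cite{ll,ver1} The Lie algebra $\so(\widetilde H)$ acts on $H^*(Y,\R)$ and preserves $B$. Cup product with $a\in H^2$ is the element
\[\alpha\mapsto a,\qquad b\mapsto(a,b)\beta\quad(b\in H^2),\qquad\beta\mapsto0.\]
The algebra contains the grading and the dual Lefschetz operators. The infinitesimal rotation of the plane $\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$ has kernel $\bigoplus_p H^{p,p}$.
\item \cite{nw,jia,bec} There is $\rho>0$ such that $\td_Y^{1/2}$ is killed by the stabiliser of $w=\alpha+\frac\rho2\beta$. For some $c>0$ and all $a\in H^2(Y,\R)$,
\begin{equation}\label{eq:nw}
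\int_Y\td_Y^{1/2}e^a=c\,(q(a)+\rho)^n.
\end{equation}
\end{enumerate}
\end{thm}

\begin{oss}
The references treat manifolds. This suffices for Theorem \ref{thm:resolution}, but Theorem \ref{thm:terminal} needs orbifolds, so we recall why the proofs apply to them.

The proof of (1) uses only the Hodge theory of \hk metrics and the fact that their three-planes of K\"ahler classes fill an open set in the Grassmannian of $H^2$. The latter follows from local Torelli. It also shows that $\so(H^2)$ kills the Chern classes.

Part (2) rests on the identity $\Lambda_\sigma\td^{1/2}=r\,\bar\sigma\td^{1/2}$ with $r>0$ \cite[Corollary 3.19]{jia}. This is the image of a relation between graphs under the Rozansky--Witten map. Such a relation holds modulo $\bar\partial$ of a form built locally from the curvature, hence on orbifolds as well; compare \cite[Section 3]{bs}. The operator $\Lambda_\sigma-r\bar\sigma$ has the form $\bar\sigma\wedge w'$ with $w'\in\R\alpha\oplus\R\beta$. Together with $\so(H^2)$ it generates the stabiliser of a vector $w=\alpha+\frac\rho2\beta$ orthogonal to $w'$. The class $1$ generates the harmonic part of $\operatorname{Sym}^n\widetilde H$ and corresponds to $\alpha^n$. Hence $B(\td^{1/2},e^a)$ is proportional to $(w,e^a\alpha)^n$, which is \eqref{eq:nw}. Finally $\rho>0$, because $\int c_2\,\omega^{2n-2}>0$ for a K\"ahler class $\omega$.
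\end{oss}

Since $\so(H^2)$ kills $\td_Y$, there is a polynomial $P_Y$, the Riemann--Roch polynomial, with $\int_Y\td_Ye^a=P_Y(q(a))$. Jiang \cite{jia} proved that it is a nonnegative combination of Chebyshev polynomials. One negative direction in $H^2$ gives a stronger statement.

\begin{prop}\label{prop:gegen}
Let $Y$ be as in Theorem \ref{thm:llv}, with $b_2(Y)\geq4$. Then there are $\gamma_0,\dots,\gamma_n\geq0$, with $\gamma_n>0$, such that
\[P_Y(t)=\sum_{K=0}^n\gamma_K\,\varphi_K\Big(1+\frac t{2\rho}\Big).\]
\begin{proof}
Choose $H_0\subset H^2(Y,\R)$ of signature $(3,1)$ containing $\operatorname{Re}\sigma$, $\operatorname{Im}\sigma$ and a K\"ahler class $\omega$. Decompose the even cohomology under $\so(\R\alpha\oplus H_0\oplus\R\beta)$, a real form of $\so_6$. The class $v=\td_Y^{1/2}$ is killed by the stabiliser $\so_5$ of $w$. The irreducible representations with such a vector are the spaces $V_K$ of harmonic polynomials of degree $K$, and in $V_K$ the vector is the zonal harmonic of $w$, up to a scalar. Hence $v=\sum v_K$, where $v_K$ is zero or a zonal vector in a copy of $V_K$. The lowest degree in that copy is $2n-2K$, so $K\leq n$ and $v_n\neq0$.

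Different $v_K$ generate $B$-orthogonal subrepresentations, and $v$ lives in degrees divisible by $4$. The matrix coefficient of a zonal vector of $\so_6$ is $\varphi_K$. Therefore, for $a\in H_0$,
\[P_Y(q(a))=B(v,e^av)=\sum_KB(v_K,e^av_K)=\sum_K\gamma_K\,\varphi_K\Big(\frac{(w,e^aw)}{(w,w)}\Big),\]
where $\gamma_K=B(v_K,v_K)$. The argument of $\varphi_K$ equals $1+q(a)/2\rho$.

Suppose $v_K\neq0$ and let $y$ be its component of degree $2n-2K$. It corresponds to a multiple of $\alpha^K$, which is nonzero because $(w,\beta)\neq0$. It is killed by $\so(H_0)$ and by the lowering operators. So $y$ is a real $\omega$-primitive class of type $(n-K,n-K)$. The coefficient of $\tau^{2K}$ in $B(v_K,e^{\tau\omega}v_K)$ is
\[\frac{(-1)^{n-K}}{(2K)!}\int_Yy^2\omega^{2K},\]
which is positive by the Hodge--Riemann relations. As $\varphi_K$ has positive leading coefficient, $\gamma_K>0$.
\end{proof}
\end{prop}

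\section{Symplectic submanifolds}\label{sec:sub}
\subsection{Intersections}
The following elementary fact is an analogue of B\'ezout's theorem, with $\bar\sigma$ in the role of the hyperplane class.

\begin{lem}\label{lem:meet}
Let $Z$ be a compact symplectic submanifold of a \hk manifold $X$. Let $Z'\to X$ be a holomorphic immersion of a compact manifold on which $\sigma$ is symplectic. If $\dim Z+\dim Z'\geq2n$, then the image of $Z'$ meets $Z$.
\begin{proof}
Let $2d$ be the codimension of $Z$. The class $[Z]\in H^{2d}(X,\Omega^{2d})$ vanishes on $X\setminus Z$. Apply the sheaf map $\Omega^{2d}\to\OO_X$ given by $\eta\mapsto(\eta\wedge\sigma^{n-d})/\sigma^n$. We get a class $\lambda\bar\sigma^d\in H^{2d}(X,\OO_X)$ which vanishes on $X\setminus Z$. Multiplying by $\sigma^n\bar\sigma^{n-d}$ gives
\[\lambda\int_X(\sigma\bar\sigma)^n=\int_Z(\sigma\bar\sigma)^{n-d}\neq0.\]
If $Z'$ missed $Z$, then $\bar\sigma^d$ would vanish in $H^{2d}(Z',\OO_{Z'})$. But $\dim Z'=2m$ with $m\geq d$, and $\int_{Z'}(\sigma\bar\sigma)^m\neq0$.
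\end{proof}
\end{lem}

\begin{cor}\label{cor:comp}
The dimensions of two distinct fixed components of an automorphism of $X$ add up to less than $2n$. In particular, if $n\geq2$, the fixed locus of a reflection consists of one mirror and finitely many points.
\end{cor}

\begin{oss}\label{oss:trivial}
If $n\geq3$, a reflection acts trivially on $H^2(X,\R)$. Indeed, a nonzero coinvariant class $a$ restricts to zero on the mirror $F$, so $a\cup[F]=0$. But $q(a)<0$, so $a$ has the hard Lefschetz property, and $a\colon H^4\to H^6$ is injective.
\end{oss}

\subsection{Positivity of characteristic forms}
For a bundle $N$ of rank two with trivial determinant, we write $\pm x$ for its Chern roots. Thus $x^2=-c_2(N)$, and any even power series in $x$ is a cohomology class.

\begin{lem}\label{lem:pos}
Let $F$ be a mirror in a \hk manifold $X$, with normal bundle $N$. Then
\[\int_F\td_F^{1/2}\,\frac{\sin(ux)}x\geq0\qquad\text{for all real }u\geq0.\]
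\begin{proof}
Let $\dim F=2m$. The unit quaternions $SU(2)$ act on forms on $F$. A real invariant two-form $\Theta$ has type $(1,1)$, and its Hermitian endomorphism anticommutes with $J$. Its eigenvalues are therefore $\pm\lambda_1,\dots,\pm\lambda_m$. So the top degree part of $e^{i\Theta}$ is
\begin{equation}\label{eq:pointwise}
\frac{(-1)^m\Theta^{2m}}{(2m)!}=\lambda_1^2\cdots\lambda_m^2\operatorname{vol}\geq0.
\end{equation}
We show that, at each point, the Chern--Weil form of the integrand divided by $u>0$ is a limit of averages of such forms $e^{i\Theta}$.

The splitting $T_X|_F=T_F\oplus N$ is parallel, so both summands have $SU(2)$-invariant curvature. Let $R^T$ and $R^N$ be their curvatures multiplied by $i/2\pi$. For vectors $z\in T_F$ and $z_0\in N$ at the given point, the two-forms $\langle R^Tz,z\rangle$ and $\langle R^Nz_0,z_0\rangle$ are real and invariant. Let $z$ be a standard complex Gaussian vector and let $z_0$ be uniform on the unit sphere. Then
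\[\mathbb{E}\,e^{i\tau\langle R^Tz,z\rangle}=\det(1-i\tau R^T)^{-1}=\prod_{j=1}^m\frac1{1+\tau^2x_j^2},\qquad
\mathbb{E}\,e^{iu\langle R^Nz_0,z_0\rangle}=\frac{\sin(ux)}{ux},\]
where $\pm x_j$ are the Chern roots of $T_F$. For Hermitian matrices, these are the Gaussian integral and the fact that the height function on a two-sphere is uniformly distributed. In each degree they are polynomial identities in the matrix entries, so they hold for matrices of two-forms. Moreover
\[\td_F^{1/2}=\prod_{j=1}^m\frac{x_j/2}{\sinh(x_j/2)}=\prod_{l\geq1}\prod_{j=1}^m\Big(1+\frac{x_j^2}{4\pi^2l^2}\Big)^{-1}.\]
Take $z_0,z_1,z_2,\dots$ independent, with $z_l$ Gaussian for $l\geq1$, and put
\[\Theta_L=u\langle R^Nz_0,z_0\rangle+\sum_{l=1}^L\frac1{2\pi l}\langle R^Tz_l,z_l\rangle.\]
Then $\mathbb{E}\,e^{i\Theta_L}$ tends to the Chern--Weil form of $\td_F^{1/2}\sin(ux)/(ux)$ as $L\to\infty$, and \eqref{eq:pointwise} gives the claim.
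\end{proof}
\end{lem}

\section{From reflections to Riemann--Roch polynomials}\label{sec:rr}
In this section $X$ is a \hk manifold with $n\geq3$, and $s$ is a reflection with mirror $F$ and normal bundle $N$.

Let $k$ be the order of $s$. Along $F$, the quotient $X/\langle s\rangle$ has transversal $A_{k-1}$ singularities. Let $Y$ be obtained by resolving them minimally. By Corollary \ref{cor:comp}, applied to the powers of $s$, the remaining singularities are isolated. So $Y$ is a symplectic orbifold. It is not flat, because its smooth locus contains rational curves. The classes pulled back from $X/\langle s\rangle$ include a positive three-space. The exceptional divisors are orthogonal to them, so they span a negative definite space. In particular $b_2(Y)\geq4$.

\begin{lem}\label{lem:two}
The reflection $s$ has order two.
\begin{proof}
Suppose $k\geq3$. Then $N=L\oplus L^{-1}$ splits into eigenbundles; put $x=c_1(L)$. Let $E_1,\dots,E_{k-1}$ be the chain of exceptional divisors. Let $e=\sum e_iE_i$, with $e_0=e_k=0$, and let $a$ be a pulled back class with $q(a)>0$. Intersections of the $E_i$ can be computed in the bundle of resolved $A_{k-1}$ surfaces associated with $L$. The structure group $\mathbb{C}^*$ has $k$ fixed points on the fibre, each with tangent weights $\pm kx$. At the $i$-th point, $e$ has weight $\pm k(e_i-e_{i-1})x$. Localisation gives
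\[\int_Ye^{2j}a^{2n-2j}=-k^{2j-2}\sum_{i=1}^k(e_i-e_{i-1})^{2j}\int_Fx^{2j-2}a^{2n-2j}\qquad(1\leq j\leq n).\]
By the Fujiki relation, the left side is a fixed nonzero multiple of $q(e)^j$. Taking $j=1$ and $j=3$, we see that
\[\sum(e_i-e_{i-1})^6\Big/\Big(\sum(e_i-e_{i-1})^2\Big)^3\]
does not depend on $e\neq0$. But it is $2/8$ for $E_1$ and $66/216$ for $E_1+2E_2$.
\end{proof}
\end{lem}

Thus $Y=\widehat X/s$, where $\widehat X$ is the blow-up of $X$ along $F$. The exceptional divisor $E\cong\mathbb{P}(N)$ lies in the smooth locus of $Y$. Put $\delta=\frac12[E]$, and \emph{normalise $q$ so that $q(\delta)=-1$}. This fixes the number $\rho$ of Theorem \ref{thm:llv} and the polynomial $P=P_Y$.

\begin{lem}\label{lem:values}
We have $P(0)+P(-1)=n+1$ and $P(0)-P(-4)=\chi(\OO_F)$.
\begin{proof}
Let $\widehat E\subset\widehat X$ be the exceptional divisor, whose class is the pullback of $\delta$. The pullback of $T_Y$ has class $T_{\widehat X}-\OO(\widehat E)+\OO(2\widehat E)$ in $K$-theory. Hence $\td_{\widehat X}$ is the pullback of $\frac12(1+e^{-\delta})\td_Y$. Integrating gives $n+1=\chi(\OO_{\widehat X})=P(0)+P(-1)$. Also
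\[\chi(\OO_F)=\chi(\OO_E)=\int_Y(1-e^{-2\delta})\td_Y=P(0)-P(-4).\qedhere\]
\end{proof}
\end{lem}

We come to the main estimate.

\begin{thm}\label{thm:rho}
With the above normalisation, $\rho\geq1/\sin^2(\pi/n)$.
\begin{proof}
Let $\xi=c_1(\OO_{\mathbb{P}(N)}(1))=-\delta|_E$. The relative tangent bundle of $E\to F$ has class $2\xi$, and the normal bundle of $E$ has class $-2\xi$. Therefore
\[\td_Y^{1/2}|_E=\td_F^{1/2}\cdot\frac\xi{\sinh\xi}.\]
A power series $h(\xi)$ pushes forward to $(h(x)-h(-x))/2x$ on $F$. Take $a=t\delta$ in \eqref{eq:nw} and differentiate in $t$:
\[c\,\frac d{dt}(\rho-t^2)^n=\frac12\int_E\td_F^{1/2}\frac{\xi\,e^{-t\xi}}{\sinh\xi}=-\frac12\int_F\td_F^{1/2}\frac{\sinh(tx)}{\sinh x}.\]
Integrating from $t-1$ to $t+1$ gives
\[\int_F\td_F^{1/2}\frac{\sinh(tx)}x=c\Big[\big(\rho-(t-1)^2\big)^n-\big(\rho-(t+1)^2\big)^n\Big].\]
Both sides are polynomials in $t$, so we may put $t=iu$ with $u$ real:
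\[\int_F\td_F^{1/2}\frac{\sin(ux)}x=2c\operatorname{Im}\big[(\rho-1+u^2+2iu)^n\big].\]
For $u>0$, let $\vartheta(u)\in(0,\pi)$ be the argument of $\rho-1+u^2+2iu$. Lemma \ref{lem:pos} says that $\sin(n\vartheta(u))\geq0$. The function $\vartheta$ is continuous and tends to $0$ as $u\to\infty$. Hence $\vartheta(u)\leq\pi/n$ for all $u>0$. Letting $u\to0$ and using $n\geq3$, we find $\rho>1$. At $u=\sqrt{\rho-1}$ we have $\sin\vartheta(u)=1/\sqrt\rho$, and the theorem follows.
\end{proof}
\end{thm}

Define $\theta_1,\theta_2\in(0,\pi)$ by $\cos\theta_1=1-\frac1{2\rho}$ and $\cos\theta_2=1-\frac2\rho$. Then $\sin(\theta_2/2)=1/\sqrt\rho=2\sin(\theta_1/2)$, so
\begin{equation}\label{eq:angles}
2\theta_1\leq\theta_2\leq\frac{2\pi}n.
\end{equation}
Proposition \ref{prop:gegen} gives
\begin{equation}\label{eq:sums}
P(0)=\sum\gamma_K,\quad P(-1)=\sum\gamma_K\varphi_K(\cos\theta_1),\quad P(-4)=\sum\gamma_K\varphi_K(\cos\theta_2).
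\end{equation}

\begin{prop}\label{prop:isolated}
If $n\geq4$, every reflection has an isolated fixed point.
\begin{proof}
Otherwise $Y$ is smooth. Then $P(0)=\chi(\OO_Y)=n+1$, and $P(-1)=0$ by Lemma \ref{lem:values}. If $n\geq5$, then $(n+2)\theta_1\leq7\pi/5<4.4$ by \eqref{eq:angles}. If $n=4$, then $\rho\geq2$, so $\theta_1\leq\arccos\frac34<0.73$ and again $(n+2)\theta_1<4.4$. By Lemma \ref{lem:first}, $\varphi_K(\cos\theta_1)>0$ for all $K\leq n$. So $P(-1)>0$ by \eqref{eq:sums}, a contradiction.
\end{proof}
\end{prop}

\begin{prop}\label{prop:none}
If $n\geq10$, there are no reflections.
\begin{proof}
By \eqref{eq:angles}, \eqref{eq:sums} and Lemma \ref{lem:second}, a reflection would satisfy
\[nP(-1)+(n+1)P(-4)>P(0).\]
Adding $P(-1)$ to both sides and using Lemma \ref{lem:values}, we get $P(-1)+P(-4)>1$. Hence $\chi(\OO_F)=n+1-P(-1)-P(-4)<n$. On the other hand $\varphi_K(\cos\theta_2)\leq1$, with strict inequality for $K=n$. So $\chi(\OO_F)=P(0)-P(-4)>0$.

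Now $F$ has a finite \'etale cover which is a product of a torus and \hk manifolds \cite{bea}. Since $\chi(\OO_F)\neq0$, the torus is a point. Thus $H^j(F,\OO_F)=0$ for odd $j$. The classes $1,\bar\sigma,\dots,\bar\sigma^{n-1}$ are nonzero on $F$, so $\chi(\OO_F)\geq n$, a contradiction.
\end{proof}
\end{prop}

\section{Commuting reflections}\label{sec:commuting}
For small $n$ we exclude a configuration of reflections instead of a single one. For $n=3$, this configuration does occur in the group of \cite{flo}.

\begin{prop}\label{prop:frame}
A \hk manifold $X$ with $n\geq4$ does not have $n+1$ distinct commuting reflections $s_0,\dots,s_n$ with $s_0s_1\cdots s_n=1$.
\begin{proof}
Suppose it does, and let $F_i$ be the mirror of the involution $s_i$. At a common point of some mirrors, the $(-1)$-eigenspaces are distinct symplectic planes. They are mutually orthogonal because the $s_i$ commute. So the mirrors meet transversally in symplectic submanifolds. By Lemma \ref{lem:meet}, each mirror meets every positive dimensional component of such an intersection.

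Let $W$ be a component of $F_3\cap\dots\cap F_n$. It is a fourfold meeting $F_0,F_1,F_2$, so it is preserved by $s_0,s_1,s_2$. These act on $W$ as the three involutions of a group $V\cong(\mathbb{Z}/2)^2$. For $\{i,j,l\}=\{0,1,2\}$, let $S_i=F_i\cap W$ and $K_i=S_j\cap S_l$. Then $S_i$ is a smooth surface and $K_i$ consists of $k_i>0$ points.

\emph{Step 1: $W^{s_i}=S_i\sqcup K_i$.} At a point of $K_i$, the involution $s_i$ acts as $-1$ on the tangent space of $W$. Conversely, let $y\in W^{s_i}\setminus S_i$. By Corollary \ref{cor:comp}, $s_i$ acts as $-1$ on $T_yX$. Hence $s_js_l=s_is_3\cdots s_n$ has a fixed component of dimension $2n-4$ through $y$. Any component of $F_j\cap F_l$ is also a fixed component of $s_js_l$ of this dimension. Since $2(2n-4)\geq2n$, the two coincide by Corollary \ref{cor:comp}. So $y\in K_i$.

\emph{Step 2: $W$ is a \hk manifold.} By \cite{bea}, $W$ has a finite \'etale Galois cover $W'$ which is a torus, the product of a $K3$ surface and a torus, the product of two $K3$ surfaces, or a \hk fourfold. In the last two cases symplectic automorphisms of $W'$ have nonzero holomorphic Lefschetz number, so $W=W'$.

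Consider the preimage of $S_0$ in $W'$. In the first case its components are translates of subtori, since they are totally geodesic. In the second and third cases $s_0$ preserves the two local factors of the metric: either they are not isometric, or we use that $s_0$ has an isolated fixed point. So the components are fibres of the projections. In all three cases a small translate of a component is a compact symplectic surface which misses the preimage of $S_0$. This contradicts Lemma \ref{lem:meet} for $Z=F_0$.

\emph{Step 3: $S_i$ is connected and $S_i^2=3k_jk_l/k_i$.} Blow up $S_0,S_1,S_2$ in $W$ and divide by $V$. By Step 1 the result is smooth, so it is a symplectic fourfold satisfying the Fujiki relation. Each component $S$ of one of the $S_i$ gives an exceptional divisor $E_S$ of negative square. Distinct ones are orthogonal, because their intersection lies over finitely many points of $W/V$. On the blow-up, the exceptional divisors satisfy $\widehat E_S^4=S^2$ and $\widehat E_S^2\widehat E_{S'}^2=S\cdot S'$. So for some $\lambda>0$,
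\[S^2=3\lambda\,q(E_S)^2,\qquad S\cdot S'=\lambda\,q(E_S)\,q(E_{S'})>0\quad(S\neq S').\]
Both claims follow.

\emph{Step 4: the Lefschetz formula.} The involution $s_j$ acts symplectically on $S_i$ with fixed locus $K_j\sqcup K_l$. Hence $k_j+k_l$ is $8$ if $S_i$ is a $K3$ surface and $16$ if it is a torus. After renumbering, $(k_0,k_1,k_2)$ is $(4,4,4)$, $(12,4,4)$ or $(8,8,8)$. As in \cite{cam}, the holomorphic Lefschetz formula for $s_0$ on $W$ reads
\[3=\frac{k_0}{16}+\int_{S_0}\frac{\td_{S_0}}{2+e^x+e^{-x}}=\frac{k_0}{16}+\frac{\chi(\OO_{S_0})}4+\frac{S_0^2}{16},\]
where $\pm x$ are the Chern roots of the normal bundle of $S_0$ in $W$. In the three cases, the right side equals $\frac32$, $\frac32$ and $2$. This is a contradiction.
\end{proof}
\end{prop}

\section{Singularities of symplectic quotients}\label{sec:quot}
The age of a symplectic matrix of finite order is half the codimension of its fixed space. By the Reid--Tai criterion, a symplectic quotient singularity is therefore terminal exactly when its group contains no linear reflection. In that case it has no crepant resolution unless the group is trivial, because quotient singularities have no small resolutions. See \cite{ver2} for a stronger statement.

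\begin{thm}\label{thm:terminal}
Let $X$ be a \hk manifold of dimension at least $20$ and let $G$ be a finite group of symplectic automorphisms. Then the fixed locus of every nontrivial element of $G$ has codimension at least $4$, and $X/G$ is terminal.
\begin{proof}
Fixed components have even codimension, so this is Proposition \ref{prop:none}.
\end{proof}
\end{thm}

\begin{thm}\label{thm:resolution}
Let $X$ be a \hk manifold of dimension at least $8$ and let $G\neq1$ be a finite group of symplectic automorphisms. Then $X/G$ has no crepant resolution.
\begin{proof}
Suppose it has one. Then every nontrivial stabiliser contains a reflection whose mirror passes through the point. Since all elements of $G$ have fixed points, $G$ contains a reflection $s_0$. By Lemma \ref{lem:two} and Proposition \ref{prop:isolated}, there is a point $p$ where $s_0$ acts as $-1$. Linearise the action of the stabiliser $G_p$ near $p$.

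We construct reflections $s_1,\dots,s_n\in G_p$ whose $(-1)$-eigenspaces in $T_pX$ are mutually orthogonal planes. Suppose $s_1,\dots,s_j$ are given, with $0\leq j<n$, and let $U$ be the sum of their planes. The subgroup of $G_p$ fixing $U$ pointwise is the stabiliser of a general point of $U$ near $p$. It contains $s_0s_1\cdots s_j\neq1$. Hence it contains a reflection $s_{j+1}$ whose mirror contains $U$. This is an involution by Lemma \ref{lem:two}, and its plane is orthogonal to $U$.

The reflections $s_0,\dots,s_n$ are distinct and commute, and their product acts trivially on $T_pX$. So their product is $1$, contradicting Proposition \ref{prop:frame}.
\end{proof}
\end{thm}

Finally, we restrict the manifolds from which a Kummer construction can start.

\begin{cor}
Let a finite group $G$ act on a compact K\"ahler manifold $M$, preserving a holomorphic symplectic form. Suppose $M/G$ is singular and has a crepant resolution $Z$ which is a \hk manifold. Then a finite \'etale cover of $M$ is a torus, a power of a $K3$ surface, or a \hk manifold of dimension at most $6$.
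\begin{proof}
By \cite{bea}, after passing to a cover and enlarging $G$ we may assume that $M$ is a product of a torus and \hk manifolds. The group permutes the factors. Each orbit of factors gives an invariant two-form, so there is only one orbit. We are reduced to $M=X^k$ with $X$ a \hk manifold of dimension at least $4$.

Let $G_0$ be the subgroup preserving every factor. Elements outside $G_0$ have fixed loci of codimension at least $4$. The exceptional divisors of $Z$ correspond to elements of age one \cite{ir}, so their centres have codimension two. Hence $M/G_0\to M/G$ induces a cover of $Z$ which is unramified in codimension one. As $Z$ is smooth and simply connected, $G=G_0$, and so $k=1$. Theorem \ref{thm:resolution} now applies.
\end{proof}
\end{cor}

\appendix
\section{Gegenbauer polynomials}
Let $0<\theta\leq\pi/2$, and put $M=K+2$ and $y=M\theta$. The polynomial $\varphi_K$ is proportional to the derivative of the Chebyshev polynomial $U_{K+1}$. This gives
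\begin{equation}\label{eq:closed}
\varphi_K(\cos\theta)=\frac3{M\sin^3\theta}\int_0^\theta\sin(M\psi)\sin\psi\,d\psi=3A\,\frac{\kappa\sin y-y\cos y}{y^3},
\end{equation}
where
\[A=\frac{M^2}{M^2-1}\Big(\frac\theta{\sin\theta}\Big)^2\geq1,\qquad\kappa=\theta\cot\theta\in[0,1].\]
We compare it with the normalised spherical Bessel function
\[J(y)=3\,\frac{\sin y-y\cos y}{y^3}.\]
This function is positive and decreasing on $[0,4.49]$. Its first zero is $4.4934\dots$, and $J\geq-0.0862$ everywhere, the minimum being at $5.763\dots$.

\begin{lem}\label{lem:first}
If $y\leq4.49$, then $\varphi_K(\cos\theta)\geq J(y)>0$.
\begin{proof}
If $y\leq\pi$, use $\sin\psi\geq\psi\sin\theta/\theta$ in the integral in \eqref{eq:closed}. This gives the lower bound $(\theta/\sin\theta)^2J(y)$. If $\pi\leq y\leq2\pi$, then $\kappa\sin y\geq\sin y$, so
\begin{equation}\label{eq:middle}
\varphi_K(\cos\theta)\geq AJ(y).
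\end{equation}
Both bounds are at least $J(y)$ when $J(y)>0$.
\end{proof}
\end{lem}

\begin{lem}\label{lem:second}
Let $n\geq10$, $K\leq n$ and $0<2\theta_1\leq\theta_2\leq2\pi/n$. Then
\[n\,\varphi_K(\cos\theta_1)+(n+1)\,\varphi_K(\cos\theta_2)>1.\]
\begin{proof}
Put $y=M\theta_2$, so that $y\leq2.4\pi<7.54$. By Lemma \ref{lem:first},
\[\varphi_K(\cos\theta_1)\geq J(M\theta_1)\geq J(y/2).\]
If $y\leq4.49$, then $\varphi_K(\cos\theta_2)>0$. Otherwise $M\geq8$, because $\theta_2\leq\pi/5$, and so $A<1.17$ for $\theta=\theta_2$. For $4.49\leq y\leq2\pi$, inequality \eqref{eq:middle} gives $\varphi_K(\cos\theta_2)\geq-0.101$. For $2\pi\leq y\leq7.54$ we have $\sin y\geq0$, so \eqref{eq:closed} gives
\[\varphi_K(\cos\theta_2)\geq-3.51\,\frac{\cos y}{y^2},\]
and the right side increases with $y$. Evaluating at the endpoints of the following intervals, we get $\varphi_K(\cos\theta_1)\geq a$ and $\varphi_K(\cos\theta_2)\geq-b$, where:
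\[
\begin{array}{|c|c|c|c|c|}
\hline
y&[0,\,6.9]&[6.9,\,7.2]&[7.2,\,7.4]&[7.4,\,7.54]\\
\hline
a&0.217&0.179&0.154&0.137\\
\hline
b&0.101&0.061&0.042&0.029\\
\hline
\end{array}
\]
In every column $a-1.1\,b>0.1$. Hence $na-(n+1)b\geq n(a-1.1\,b)>1$.
\end{proof}
\end{lem}

\end{document}
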